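\documentclass{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abv}[1]{\lvert #1 \rvert}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\OO{\mathcal{O}}
\def\sli{\mathcal{P}}
\def\Per{\mathfrak{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
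\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}

\begin{document}

\title[The full space of stability conditions on a K3 surface]
{The full space of stability conditions on a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all stability conditions with the support property on a complex
projective K3 surface: each of them is carried by an autoequivalence into the
component constructed by Bridgeland. The whole stability manifold is therefore
a covering space of Bridgeland's period domain, and for Picard rank one it is
connected and contractible. We also prove connectedness and contractibility for
the Kuznetsov component of a cubic fourfold whose Mukai lattice has no roots.
\end{abstract}
\maketitle

\section{Introduction}
Bridgeland \cite{Br1} attached to a triangulated category $\D$ a complex
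manifold $\Stab(\D)$ of stability conditions. For the derived category of a
projective K3 surface $X$, he constructed one connected component
$\Stab^{\dagger}(X)$ and described it as a covering space of a period domain
\cite{Br2}. He conjectured that this component is simply connected and is
preserved by all autoequivalences. Bayer and Bridgeland \cite{BB} proved the
conjecture for Picard rank one.

These results concern $\Stab^{\dagger}(X)$ and its translates under
autoequivalences. They leave open whether $X$ has any other stability
conditions, and in particular whether $\Stab(X)$ is connected. To our knowledge
this has not been decided for any projective K3 surface. Huybrechts, Macr\`i
and Stellari \cite{HMS1} answered the corresponding question for generic
twisted and generic non-projective K3 surfaces, which have at most one
spherical object up to shift. A projective K3 surface has infinitely many.
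For other smooth projective varieties the stability manifold can be
disconnected, by recent work of Nordskova \cite{No} and of Ouchi and Yoshida
\cite{OY}.

In this paper we show that a K3 surface has no other stability conditions.
The guiding idea is taken from Ikeda's work on preprojective algebras
\cite[Section 5]{Ik}. He locates the central charges by finding semistable
objects whose rays are dense in the imaginary cone; the support property then
keeps the kernel of the central charge away from this cone. In \cite{Ik} the
semistable objects come from quiver representations, which are available
because the component is known in advance. Our main task is to produce them
on a component about which nothing is known.

\subsection{Summary of results}
We work over $\C$. All stability conditions are numerical and have the support
property with respect to the whole numerical Grothendieck group.

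Let $X$ be a projective K3 surface, let $\Lambda=\Z\oplus\NS(X)\oplus\Z$ be its
Mukai lattice, and let
\begin{equation*}
\pi\colon\Stab(X)\longrightarrow\Hom_{\Z}(\Lambda,\C)
\end{equation*}
be the map which takes the central charge. The central charges whose kernel in
$\Lambda\otimes\R$ is negative definite and contains no $v\in\Lambda$ with
$v^2=-2$ form an open set $\Per_0$ with two connected components. One of them,
$\Per_0^+$, is the image of $\Stab^{\dagger}(X)$. Let
$\Aut^0(X)\subset\Aut D^b(X)$ be the subgroup which acts trivially on
$H^*(X,\Z)$.

\begin{thm}
\label{main}
Let $X$ be any complex projective K3 surface. Every stability condition on
$D^b(X)$ is carried into $\Stab^{\dagger}(X)$ by an autoequivalence. The image
of $\pi$ is $\Per_0^+$, the map
\begin{equation*}
\pi\colon\Stab(X)\longrightarrow\Per_0^+
\end{equation*}
is a covering, and $\Aut^0(X)$ acts simply transitively on its fibres.
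\end{thm}

Together with \cite{BB}, this settles the connectedness problem for the very
general polarized K3 surface of every degree.

\begin{cor}
\label{rank_one}
If $X$ has Picard rank one, then $\Stab(X)$ is connected and contractible.
\end{cor}

In any Picard rank, Theorem \ref{main} removes the hypothesis
$\sigma\in\Stab^{\dagger}(X)$ from every statement that is invariant under
autoequivalences. For example, for every $\sigma\in\Stab(X)$ the semistable
objects of given class and phase form an algebraic stack of finite type
\cite{To}, with a projective coarse moduli space if $\sigma$ is generic
\cite{BM}.

The method also applies to K3 categories which contain no point objects. Let
$W$ be a smooth cubic fourfold, and let $\Ku(W)$ be the right orthogonal of
$\OO_W,\OO_W(1),\OO_W(2)$ in $D^b(W)$.

\begin{thm}
\label{cubic}
If the numerical Mukai lattice of $\Ku(W)$ contains no $v$ with $v^2=-2$, then
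$\Stab(\Ku(W))$ is connected and contractible.
\end{thm}

There is no restriction on the rank of the lattice. For rank two, compare the
uniqueness criterion of Feyzbakhsh and Pertusi \cite{FP}.

In both theorems we decompose the general member of a known moduli space with
respect to the unknown stability condition. The holomorphic $2$-form on the
moduli space forces exactly one factor to be non-rigid. For Theorem
\ref{cubic} there are no rigid objects, so the general member is semistable
and Ikeda's argument applies at once. For Theorem \ref{main} the moduli space
is $X$ itself. We show that the non-rigid factors of the sheaves $\OO_x$
extend to a complete family of stable objects parametrized by $X$. This gives
an autoequivalence, after which slope semistable sheaves supply the dense set
of rays.

Several tools are borrowed. The study of stable factors by Mukai's lemma comes
from \cite{Mu,HMS1,BB}, and the use of $2$-forms goes back to Mumford
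\cite{Mum}. Families of semistable objects are controlled by the work of
Abramovich and Polishchuk \cite{AP}. The intersection theorem is used in the
manner of Bridgeland and Maciocia \cite{BrM}.

\subsection{Further problems}
We do not prove that $\Stab(X)$ is connected when the Picard rank is greater
than one. By Theorem \ref{main}, connectedness is equivalent to the assertion
that $\Aut D^b(X)$ preserves $\Stab^{\dagger}(X)$, which is a part of
\cite[Conjecture 1.2]{Br2}. For cubic fourfolds we leave the following
question.

\begin{problem}
Does $\Aut\Ku(W)$ act transitively on the connected components of
$\Stab(\Ku(W))$ for every smooth cubic fourfold $W$?
\end{problem}

\section{Mukai lattices of K3 categories}

\subsection{The categories}
Throughout, $\D\subset D^b(W)$ denotes one of two categories: either $W=X$ is a
projective K3 surface and $\D=D^b(X)$, or $W$ is a smooth cubic fourfold and
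$\D=\Ku(W)$. In both cases $[2]$ is a Serre functor of $\D$. The numerical
Grothendieck group $\Lambda$ of $\D$, with the pairing
\begin{equation*}
(v(E),v(F)):=-\chi(E,F),
\end{equation*}
is an even lattice of signature $(2,\rho)$ for some $\rho\ge0$; see
\cite{Br2,BLMS}. A root is a class $v\in\Lambda$ with $v^2=-2$. We write
$\Lambda_{\R}:=\Lambda\otimes\R$ and
\begin{equation*}
\Hom^i(E,F):=\Hom(E,F[i]),\qquad e(E):=\dim\Hom^1(E,E).
\end{equation*}
An object is rigid if $e(E)=0$. If $E$ lies in the heart of a bounded
t-structure, then Serre duality gives
\begin{equation}
\label{euler}
e(E)=v(E)^2+2\dim\End(E).
\end{equation}

A family over a smooth quasi-projective variety $T$ is an object
$\E\in D^b(W\times T)$ whose derived fibres $\E_t$ at closed points lie in
$\D$. The class $v(\E_t)$ is locally constant.

\subsection{The imaginary cone}
For $Z\in\Hom_{\Z}(\Lambda,\C)$, we denote by $\ker Z$ the kernel of $Z$ in
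$\Lambda_{\R}$. Let $\Per$ be the set of all $Z$ for which $\ker Z$ is negative
definite. For such $Z$, the space $(\ker Z)^{\perp}$ is a positive definite
plane which $Z$ maps isomorphically onto $\C$. The set $\Per$ has two connected
components, exchanged by complex conjugation. Each is a principal
$GL_2^+(\R)$-bundle over the contractible space of positive definite planes.
Let $\Per_0\subset\Per$ be the subset where $\ker Z$ contains no root.

\begin{defi}
\label{cone}
Let $V\subset\Lambda_{\R}$ be a non-degenerate subspace which is defined over
$\Q$ and contains a vector of positive square. The imaginary cone of $V$ is
\begin{equation*}
I(V):=\{\,v\in V\mid v^2\ge0\,\}.
\end{equation*}
\end{defi}

Unlike the imaginary cone of a Kac--Moody root system, it is not convex.

\begin{lem}
\label{dense}
The rays through the primitive classes $v\in V\cap\Lambda$ with $v^2>0$ are
dense in $I(V)$.
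\end{lem}
\pf They are dense in the open subset of $V$ where $v^2>0$. If $v\in V$ is
non-zero and isotropic, choose $w\in V$ with $(v,w)>0$. Then $(v+tw)^2>0$ for
small $t>0$.
\epf

\section{Modifications by spherical objects}

\subsection{Mukai's lemma}
We recall the following inequality with its proof.

\begin{lem}[\cite{Mu,HMS1,BB}]
\label{mukai}
If $A\to E\to B$ is an exact triangle in $\D$ with $\Hom(A,B)=0$, then
$e(A)+e(B)\le e(E)$.
\end{lem}
\pf The complex $\RHom(E,E)$ has a filtration with graded pieces
\begin{equation*}
\RHom(B,A),\qquad\RHom(A,A)\oplus\RHom(B,B),\qquad\RHom(A,B).
\end{equation*}
In the spectral sequence, the first cohomology of the middle piece receives a
differential only from $\Hom(A,B)$, and maps only to
$\Hom^2(B,A)\cong\Hom(A,B)^*$. Both spaces vanish, so it is a subquotient of
$\Hom^1(E,E)$.
\epf

\subsection{Modifications}
An object $S$ is spherical if $\Hom^i(S,S)$ is $\C$ for $i=0,2$ and is zero
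otherwise. For such $S$ put
\begin{align*}
L_S(E)&:=\Cone\bigl(\Hom(S,E)\otimes S\to E\bigr),\\
R_S(E)&:=\Cone\bigl(E\to\Hom(E,S)^*\otimes S\bigr)[-1].
\end{align*}
Only morphisms of degree zero are used, so these are not the spherical twists.
We regard them as operations on isomorphism classes. A modification is a finite
composition of such operations.

\begin{lem}
\label{modification}
Let $m$ be a modification.
\begin{itemize}
\item[(1)] We have $m(E\oplus E')\cong m(E)\oplus m(E')$ and
$e(m(E))\le e(E)$.
\item[(2)] For a family $\E$ over an irreducible variety $T$, there is a family
$\F$ over a dense open subset $U\subset T$ with $\F_t\cong m(\E_t)$ for all
$t\in U$.
\end{itemize}
\end{lem}
\pf It is enough to treat $m=L_S$, since $R_S$ is dual. Additivity is clear.
The vanishing of $\Hom^1(S,S)$ gives $\Hom(S,L_S(E))=0$, so the inequality
follows from Lemma \ref{mukai}.

For (2), choose $U$ affine and so small that all cohomology modules of the
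perfect complex $K=\RHom(S\boxtimes\OO_U,\E|_U)$ are free. Then
$H^0(K)\otimes\C(t)=\Hom(S,\E_t)$ for $t\in U$. Take for $\F$ the cone of the
evaluation map $S\boxtimes H^0(K)\to\E|_U$.
\epf

\section{Bridgeland stability conditions}

\subsection{The support property and the imaginary cone}
We refer to \cite{Br1} for the definition of a stability condition
$\sigma=(Z,\sli)$. A semistable class is the class of a non-zero semistable
object. The support property asks for a constant $C$ with
\begin{equation}
\label{support}
\norm{v}\le C\abv{Z(v)}
\end{equation}
for all semistable classes $v$, where $\norm{\cdot}$ is a fixed norm on
$\Lambda_{\R}$. It implies that each $\sli(\phi)$ has finite length. The stable
factors of an object are the Jordan--H\"older factors of its
Harder--Narasimhan (HN) factors. By Serre duality, if $E\in\sli(\phi)$ and
$E'\in\sli(\phi')$, then
\begin{equation}
\label{range}
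\Hom^k(E,E')\neq0\quad\Longrightarrow\quad0\le\phi'+k-\phi\le2.
\end{equation}

We collect some standard facts; see \cite[Theorem 1.2, Lemmas 6.1 and
6.4]{Br1}, \cite[Section 9]{Br2} and \cite[Section 7]{BrSm}.

\begin{prop}
\label{standard}
\begin{itemize}
\item[(1)] The map $\pi\colon\Stab(\D)\to\Hom_{\Z}(\Lambda,\C)$ is a local
homeomorphism, and the constant in \eqref{support} can be chosen locally
uniformly.
\item[(2)] For a fixed object, stability is an open condition on $\sigma$ and
semistability is a closed condition.
\item[(3)] Suppose that $(Z,\sli)$ and $(Z,\sli')$ have the same central
charge. If there is $c<1$ with $\sli(\phi)\subset\sli'([\phi-c,\phi+c])$ for
all $\phi$, then $\sli=\sli'$.
\end{itemize}
\end{prop}

We call $\sigma$ rational if $Z(\Lambda)\subset\Q(i)$. By (1), rational
stability conditions are dense in $\Stab(\D)$.

The next lemma is the argument of \cite[Section 5.2]{Ik}, transferred to a
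Mukai lattice.

\begin{lem}
\label{ikeda}
Let $\sigma=(Z,\sli)\in\Stab(\D)$, and let $V\supset\ker Z$ be a subspace as in
Definition \ref{cone}. If every primitive $v\in V\cap\Lambda$ with $v^2>0$ is a
semistable class, then $Z\in\Per$.
\end{lem}
\pf The inequality \eqref{support} is closed and invariant under scaling. By
Lemma \ref{dense} it holds on all of $I(V)$. Hence $\ker Z\cap I(V)=\{0\}$,
which means that $\ker Z$ is negative definite.
\epf

\subsection{Families of semistable objects}
For an arbitrary stability condition we cannot assume that moduli spaces of
finite type exist. We use only the following results, which need no
boundedness.

\begin{thm}[\cite{AP}]
\label{AP}
\begin{itemize}
\item[(1)] If $(Z,\sli)$ is rational, then $\sli((0,1])$ is noetherian.
\item[(2)] Let $\A$ be the noetherian heart of a bounded t-structure on
$D^b(W)$. Let $\E\in D^b(W\times T)$, with $T$ smooth and quasi-projective. If
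$\E_{t_0}\in\A$, then for all $t$ in a Zariski neighbourhood of $t_0$, the
$\A$-cohomology of $\E_t$ vanishes in positive degrees.
\item[(3)] Let $(Z,\sli)$ be a rational stability condition on $D^b(X)$, and
let $C^{\circ}$ be a dense open subset of a smooth curve $C$. Every family of
objects of $\sli(1)$ over $C^{\circ}$ extends to a family of objects of
$\sli(1)$ over $C$.
\end{itemize}
\end{thm}

Parts (1) and (3) are \cite[Proposition 5.0.1 and Theorem 4.1.1]{AP}. Part (2)
is the open heart property \cite[Proposition 3.3.2]{AP}, combined with the
right t-exactness of restriction to a fibre. Multiplying $Z$ by an element of
$\Q(i)$, we can apply (3) to any phase, and (1) to $\sli((\psi,\psi+1])$ for a
dense set of $\psi\in\R$.

\begin{lem}
\label{open}
Let $\sigma=(Z,\sli)\in\Stab(\D)$ be rational and let $\E$ be a family over
$T$. For each $\phi$, the set of $t$ with $0\neq\E_t\in\sli(\phi)$ is Zariski
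open.
\end{lem}
\pf We first check that Theorem \ref{AP} (2) applies to a noetherian heart $\A$
in $\Ku(W)$. This subcategory is admissible, and the quotient is the derived
category of a finite dimensional algebra. Glue $\A$ to the module category of
that algebra \cite[Section 1.4]{BBD}. The result is a bounded t-structure on
$D^b(W)$ for which the inclusion of $\Ku(W)$ is t-exact. Its heart contains
$\A$ as a Serre subcategory with quotient of finite length, and each object has
a largest subobject in $\A$. This heart is therefore noetherian, and we apply
the theorem to it. The same holds for the image $\D^{\vee}$ of $\D$ under the
derived dual.

Now let $0\neq\E_{t_0}\in\sli(\phi)$ have class $v$, and let
$0<\varepsilon<1/4$. Choose $\psi\in(\phi-\varepsilon,\phi)$ such that
$\sli((\psi,\psi+1])$ is noetherian. For $t$ near $t_0$, all HN factors of
$\E_t$ then have phase greater than $\phi-\varepsilon$. The formulas
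\begin{equation*}
Z^{\vee}(E^{\vee})=\overline{Z(E)},\qquad
\sli^{\vee}(\theta)=\sli(-\theta)^{\vee}
\end{equation*}
define a rational stability condition on $\D^{\vee}$. The same argument for the
dual family shows that these phases are also less than $\phi+\varepsilon$.

So, near $t_0$, the class $w$ of any HN factor of $\E_t$ satisfies
$\abv{Z(w)}\le\sqrt2\,\abv{Z(v)}$. By \eqref{support}, $w$ lies in a finite set
which does not depend on $\varepsilon$. For small $\varepsilon$, the only phase
in $(\phi-\varepsilon,\phi+\varepsilon)$ that such a class can have is $\phi$.
\epf

\subsection{Objects with few self-extensions}
Fix $\sigma\in\Stab(\D)$. By \eqref{euler}, a stable object is either spherical
or has $v^2\ge0$. We call a stable object extremal for $E\neq0$ if, in the
relevant category $\sli(\phi)$, it is a subobject of the first HN factor of $E$
or a quotient of the last one. The following is a variant of results in
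\cite[Section 2]{HMS1}.

\begin{lem}
\label{extremal}
Let $E\in\D$ be non-zero.
\begin{itemize}
\item[(1)] If $e(E)=0$, then all extremal objects for $E$ are spherical.
\item[(2)] If $e(E)\le2$, then either $E$ has a spherical extremal object, or
$E$ is stable and $e(E)=2$.
\end{itemize}
\end{lem}
\pf Suppose that $F$ is extremal and not spherical. By symmetry we may assume
that it is a subobject of the first HN factor. Let $A$ be the largest subobject
of that factor whose stable factors are all isomorphic to $F$. Let $k$ be its
length, and put $B=\Cone(A\to E)$. Then $\Hom(A,B)=0$, so Lemma \ref{mukai} and
\eqref{euler} give
\begin{equation*}
e(E)\ge k^2v(F)^2+2\dim\End(A)+e(B)\ge2.
\end{equation*}
This proves (1).

If $e(E)\le2$, we obtain $v(F)^2=0$, $\End(A)=\C$ and $e(B)=0$. Since $F$ is
both a subobject and a quotient of $A$, it follows that $A=F$. If $B=0$, then
$E=F$. Otherwise a stable quotient of the last HN factor of $B$ is spherical by
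(1), and it is extremal for $E$.
\epf

\begin{cor}
\label{reduce}
If $e(E)\le2$, there is a modification $m$, built from $\sigma$-stable
spherical objects, such that $m(E)$ is either zero or stable with $e(m(E))=2$.
\end{cor}
\pf Suppose that a stable spherical object $S$ is a subobject of the first HN
factor $A$ of $E$. Then $\Hom(S,E)=\Hom(S,A)$, and $\Hom(S,A)\otimes S\to A$ is
injective. So $L_S(E)$ has fewer stable factors than $E$, counted with
multiplicity. The dual statement holds for $R_S$. We conclude by induction,
using Lemma \ref{extremal} (2) and Lemma \ref{modification} (1).
\epf

\section{Proof of the main theorem}
In this section $\D=D^b(X)$. We fix an arbitrary connected component
$\Sigma\subset\Stab(X)$.

\subsection{Stable factors of a general point}

\begin{prop}
\label{general_point}
Let $\sigma\in\Sigma$. There are a dense open subset $U\subset X$, a family
$\F$ over $U$ and a point $x_0\in U$ such that
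\begin{itemize}
\item[(1)] $\F_{x_0}$ is $\sigma$-stable and $e(\F_{x_0})=2$,
\item[(2)] $e(\F_x\oplus\F_{x'})\le4$ for all $x\neq x'$ in $U$.
\end{itemize}
\end{prop}
\pf Two stable spherical objects of the same class and phase have Euler pairing
$2$, so they are isomorphic. Hence there are only countably many stable
spherical objects. They give countably many modifications, and they generate a
countable subgroup $N$ of the full Grothendieck group $K(X)$.

Apply Corollary \ref{reduce} to $\OO_x$ for each $x\in X$. If the outcome is
zero, then $[\OO_x]\in N$, so $[x]=-c_2(\OO_x)$ lies in a fixed countable
subset of $CH_0(X)$. Since $p_g(X)>0$, Mumford's theorem \cite{Mum} shows that
the points in one rational equivalence class form a countable union of proper
closed subsets of $X$. But $X$ is not a countable union of proper closed
subsets. Hence there is a single modification $m$ for which the set
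\begin{equation*}
\Xi=\{\,x\in X\mid m(\OO_x)\text{ is stable and }e(m(\OO_x))=2\,\}
\end{equation*}
is Zariski dense.

Lemma \ref{modification} (2), applied to the structure sheaf of the diagonal,
gives $U$ and $\F$ with $\F_x\cong m(\OO_x)$. Take $x_0\in\Xi\cap U$. Statement
(2) follows from Lemma \ref{modification} (1), because
$e(\OO_x\oplus\OO_{x'})=4$.
\epf

Put $u:=v(\F_{x_0})$, so that $u^2=0$. We now move $\sigma$ slightly. By
Proposition \ref{standard}, in a small neighbourhood of $\sigma$ the object
$\F_{x_0}$ remains stable, and the semistable classes $w$ with
$\abv{Z(w)}\le\abv{Z(u)}$ lie in a fixed finite set. If $w$ is not proportional
to $u$, then the condition $Z(w)/Z(u)\notin\R$ is open and dense. So we may
assume from now on that $\sigma=(Z,\sli)\in\Sigma$ is rational, that $\F_{x_0}$
is stable of some phase $\phi$, and that
\begin{equation}
\label{generic}
E\in\sli(\phi),\quad\abv{Z(E)}\le\abv{Z(u)}
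\quad\Longrightarrow\quad v(E)\in\Q u.
\end{equation}
We do not yet know that $u$ is primitive.

\subsection{The moduli surface}
The objects $E\in D^b(X)$ with $\End(E)=\C$ and $\Hom^{<0}(E,E)=0$ form a
$\mathbb{G}_m$-gerbe over an algebraic space $\mathfrak{M}$ which is locally of
finite type \cite{Li}. The space $\mathfrak{M}$ is smooth, has tangent space
$\Hom^1(E,E)$ at $E$, and carries a nowhere degenerate $2$-form \cite{In}. Let
\begin{equation*}
Y:=\{\,E\in\mathfrak{M}\mid E\in\sli(\phi),\ \abv{Z(E)}\le\abv{Z(u)}\,\}.
\end{equation*}
This is an open subspace by Lemma \ref{open}. A priori it need not be of finite
type.

\begin{lem}
\label{orthogonal}
The points of $Y$ are the stable objects $E\in\sli(\phi)$ with
$\abv{Z(E)}\le\abv{Z(u)}$. Distinct points $E,E'$ satisfy $\Hom^i(E,E')=0$ for
all $i$. The space $Y$ is smooth, separated and of dimension two.
\end{lem}
\pf Let $E,E'$ be non-isomorphic stable objects as in the statement. By
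stability and Serre duality, $\Hom^i(E,E')=0$ for $i\neq1$. By \eqref{generic}
we have $\chi(E,E')=0$, so the group vanishes for $i=1$ too. It follows that an
object of $Y$ is a direct sum of objects each of which has only one stable
factor up to isomorphism. Since its endomorphisms are scalar, it is stable.
Conversely, stable objects belong to $\mathfrak{M}$. The dimension is given by
\eqref{euler}.

Consider two families $\E,\E'$ of objects of $Y$ over a scheme of finite type.
As negative Hom groups vanish on the fibres, the functor of morphisms
$\E\to\E'$ is represented by the linear scheme of a coherent sheaf. The fibres
of this sheaf have dimension at most one, and every non-zero map
$\E_t\to\E'_t$ is an isomorphism. So the pullback of the diagonal of $Y$ is the
scheme-theoretic support of this sheaf, which is closed.
\epf

\begin{lem}
\label{curves}
Let $C^{\circ}$ be a dense open subset of a smooth connected projective curve
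$C$. Every family of objects of $Y$ over $C^{\circ}$ extends to a family of
objects of $Y$ over $C$.
\end{lem}
\pf By Theorem \ref{AP} (3) there is an extension $\G$ with fibres in
$\sli(\phi)$. Let $c\in C$, and let $G$ be a stable subobject of $\G_c$ in
$\sli(\phi)$. All stable factors of $\G_c$ are points of $Y$. Choose a
connected affine \'etale neighbourhood $(T,s_0)\to(Y,G)$ which carries a
tautological family $\HH$. Let $K$ be the perfect complex on $T\times C$ with
fibres $\RHom(\HH_s,\G_t)$.

These fibres have cohomology only in degrees $0,1,2$. Hence $K$ is locally a
complex of vector bundles with three terms. By the intersection theorem (see
\cite[Section 5]{BrM}), every component of the support of such a complex has
codimension at most two. Here it thus has dimension at least one.

The support contains $(s_0,c)$. By Lemma \ref{orthogonal} it meets
$T\times\{c\}$ only where $\HH_s$ is a stable factor of $\G_c$, and this is a
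finite set. So the support contains a point $(s,t)$ with $t\in C^{\circ}$.
Then $\HH_s\cong\G_t$, again by Lemma \ref{orthogonal}. Therefore
$v(G)=v(\G_c)$, and $\G_c=G$ is stable.
\epf

After shrinking $U$ around $x_0$, the family $\F$ defines a morphism
$j\colon U\to Y$. Let $Y^{\circ}$ be the connected component of $Y$ which
contains its image.

\begin{prop}
\label{surface}
The morphism $j$ extends to an isomorphism $X\cong Y^{\circ}$.
\end{prop}
\pf If $\F_x\cong\F_{x'}$, then $e(\F_x\oplus\F_{x'})=8$. So $j$ is injective by
Proposition \ref{general_point} (2).

Let $Y'\subset Y^{\circ}$ be a quasi-compact open subspace containing $j(U)$.
A smooth separated algebraic space of finite type and dimension two is a
quasi-projective surface \cite[Chapter V, Section 4]{Kn}. Thus $Y'$ is an
irreducible smooth surface, and $j\colon U\to Y'$ is an open immersion. A
birational map from a smooth projective surface to a K3 surface is a morphism.
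Applying this to a compactification of $Y'$, we extend $j^{-1}$ to a morphism
$Y'\to X$. These extensions glue to a morphism $f\colon Y^{\circ}\to X$.

Let $\omega_X$ and $\omega_Y$ be the nowhere vanishing $2$-forms on $X$ and
$Y^{\circ}$. Write $f^*\omega_X=g\,\omega_Y$, where $g$ is a non-zero regular
function on $Y^{\circ}$. For any irreducible curve in $U$, Lemma \ref{curves}
extends $j$ to a morphism from its smooth projective model to $Y^{\circ}$. So
$g\circ j$ is constant on every such curve, and hence $g$ is a non-zero
constant. Thus $f$ is \'etale. Being birational and separated, it is an open
immersion.

Finally, every $x\in X$ lies on an irreducible curve which meets $U$. Lemma
\ref{curves} for this curve shows that $x$ is in the image of $f$.
\epf

\begin{cor}
\label{equivalence}
There is $\Phi\in\Aut D^b(X)$ such that $\Phi(\OO_x)$ is $\sigma$-stable of
phase $\phi$ for all $x\in X$.
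\end{cor}
\pf The family $\F$ trivializes the gerbe on $Y^{\circ}\cong X$ over $U$. Since
$X$ is smooth, the restriction $H^2(X,\mathbb{G}_m)\to H^2(U,\mathbb{G}_m)$ is
injective. So there is a universal family in $D^b(X\times X)$. Let $\Phi$ be
the integral functor that it defines. By Lemma \ref{orthogonal}, we have
$\End(\Phi(\OO_x))=\C$, and $\Hom^i(\Phi(\OO_x),\Phi(\OO_{x'}))=0$ unless
$x=x'$ and $0\le i\le2$. As the canonical bundle is trivial, these conditions
imply that $\Phi$ is an equivalence, by the criterion of Bondal--Orlov and
Bridgeland \cite{Br0}.
\epf

\subsection{The central charge}
We recall two results of Bridgeland. The first makes no assumption on the
central charge.

\begin{prop}[\cite{Br2}, Lemma 10.1 and Sections 10--11]
\label{geometric}
Let $(Z,\sli)\in\Stab(X)$, and assume that all $\OO_x$ are stable of phase $1$.
\begin{itemize}
\item[(1)] The sheaves in $\sli((0,1])$ and the sheaves in $\sli((-1,0])$ form
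a torsion pair in $\mathrm{Coh}(X)$, and the first class contains all torsion
sheaves. A stable object of $\sli(1)$ is either some $\OO_x$ or of the form
$E[1]$ with $E$ locally free.
\item[(2)] If $Z\in\Per_0$, then $(Z,\sli)\in\Stab^{\dagger}(X)$.
\end{itemize}
\end{prop}

We verify the hypothesis of (2) by means of the imaginary cone. The conclusion
can also be deduced from the description of geometric stability conditions on
surfaces in \cite{FLZ,De}.

\begin{prop}
\label{positive}
If $(Z,\sli)\in\Stab(X)$ is rational and all $\OO_x$ are stable of phase $1$,
then $Z\in\Per_0$.
\end{prop}
\pf Write $\Im Z(r,c,s)=h\cdot c-br$ with $h\in\NS(X)\otimes\Q$ and $b\in\Q$.
By Proposition \ref{geometric} (1), objects of $\sli(1)$ have rank at most
zero, and those of rank zero have finite support. For a curve $C\subset X$, the
sheaf $\OO_C$ therefore lies in $\sli((0,1])$ but not in $\sli(1)$. Hence
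$h\cdot C>0$. In particular $h$ is nef and non-zero, so a multiple of $h$ is
effective by Riemann--Roch. This gives $h^2>0$, and $h$ is ample.

Let $E$ be a $\mu_h$-stable torsion-free sheaf with $\Im Z(E)=0$. The torsion
pair gives a sequence $0\to E'\to E\to E''\to0$ in which $\Im Z(E')\ge0$ and
$E''$ is torsion-free. By slope stability, $E'=0$ or $E'=E$. In the second case
$E$ would be an object of $\sli(1)$ of positive rank, which is impossible. So
$E\in\sli((-1,0])$, and hence $E\in\sli(0)$. Taking extensions, we see that
every $\mu_h$-semistable torsion-free sheaf with $\Im Z=0$ lies in $\sli(0)$.

Put $V:=\ker\Im Z=(0,h,b)^{\perp}$. This is a rational subspace of signature
$(1,\rho)$ which contains $\ker Z$. Let $v=(r,c,s)\in V\cap\Lambda$ satisfy
$v^2>0$ or $v^2=-2$. If $r=0$, then $h\cdot c=0$ and $c^2=v^2$, which
contradicts the Hodge index theorem or Riemann--Roch. So $r\neq0$. By the
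existence theorem of Mukai, Kuleshov and Yoshioka \cite[Chapter 10, Theorem
2.7]{Hu2}, every class of positive rank and square at least $-2$ is the class
of an $h$-semistable torsion-free sheaf. Hence $v$ and $-v$ are semistable
classes for $(Z,\sli)$.

Lemma \ref{ikeda} now gives $Z\in\Per$. The roots in $V$ are semistable
classes, so none of them lies in $\ker Z$.
\epf

\subsection{The covering}
We need the following known facts about $\Stab^{\dagger}(X)$.

\begin{thm}
\label{known}
\begin{itemize}
\item[(1)] The map $\Stab^{\dagger}(X)\to\Per_0^+$ is a Galois covering. The
stabilizer of $\Stab^{\dagger}(X)$ in $\Aut^0(X)$ acts freely on it and is the
group of deck transformations \cite[Theorem 1.1 and Section 13]{Br2}.
\item[(2)] Every autoequivalence acts on $H^*(X,\Z)$ by an orientation
preserving Hodge isometry \cite{HMS2}. Every such isometry is induced by an
autoequivalence which preserves $\Stab^{\dagger}(X)$
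\cite[Proposition 7.9]{Ha}.
\item[(3)] If $X$ has Picard rank one, then $\Stab^{\dagger}(X)$ is
contractible and is preserved by $\Aut D^b(X)$ \cite[Theorem 1.3]{BB}.
\end{itemize}
\end{thm}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $\sigma\in\Sigma$ and $\Phi$ be as in Corollary \ref{equivalence}. Then
$\Phi^{-1}\sigma$ is rational, and all $\OO_x$ are stable of the same phase
for it. The action of $\C$ preserves each component. Using it, we can make this
phase equal to $1$ while keeping the central charge rational. Propositions
\ref{positive} and \ref{geometric} (2) now give
\begin{equation*}
\Sigma=\Phi\bigl(\Stab^{\dagger}(X)\bigr).
\end{equation*}
This is the first assertion.

By Theorem \ref{known} (2), there is $\Psi$ which preserves
$\Stab^{\dagger}(X)$ and satisfies $\Phi\Psi^{-1}\in\Aut^0(X)$. So $\Aut^0(X)$
acts transitively on the components of $\Stab(X)$. Since $\pi$ is invariant
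under $\Aut^0(X)$, the remaining assertions follow from Theorem \ref{known}
(1).
\epf

Corollary \ref{rank_one} follows from Theorem \ref{main} and Theorem
\ref{known} (3).

\section{Kuznetsov components of cubic fourfolds}
In this section $\D=\Ku(W)$, and we assume that $\Lambda$ has no roots. Then
$\Per_0=\Per$. By Lemma \ref{extremal} (1), $\D$ has no non-zero rigid objects.

\subsection{Common semistable objects}
The known part of $\Stab(\D)$ is described as follows.

\begin{thm}[\cite{BLMS}, Section 9; \cite{BLMNPS}, Section 29]
\label{known_cubic}
There is a component $\Stab^{\dagger}(\D)$ which is a covering space of a
component $\Per^+$ of $\Per$. Let $v$ be primitive with $v^2>0$, and let
$\tau\in\Stab^{\dagger}(\D)$ lie outside the locally finite set of walls for
$v$. Then the $\tau$-stable objects of class $v$ and fixed phase have a moduli
space $M$, which is a smooth projective irreducible holomorphic symplectic
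variety of dimension $v^2+2$. A quasi-universal family induces a Hodge isometry
from the orthogonal of $v$ in the topological Mukai lattice onto $H^2(M,\Z)$.
\end{thm}

In place of Mumford's theorem we use the $2$-forms defined by the Atiyah class,
as in \cite{KM}. Fix an isomorphism $H^3(W,\Omega^1_W)\cong\C$. For a smooth
variety $T$ and $\G\in D^b(W\times T)$, let $\omega(\G)$ be the K\"unneth
component of $\ch_3(\G)\in H^3(W\times T,\Omega^3_{W\times T})$ in
\begin{equation*}
H^3(W,\Omega^1_W)\otimes H^0(T,\Omega^2_T)\cong H^0(T,\Omega^2_T).
\end{equation*}
It has the following properties.
\begin{itemize}
\item[(a)] It is additive in exact triangles and commutes with pullback.
\item[(b)] It extends to every smooth compactification of $T$, because $\G$
does.
\item[(c)] If it is non-degenerate at $t$, then $e(\G_t)\ge\dim T$. Indeed,
$\ch_3$ is a multiple of the trace of the cube of the Atiyah class, and the
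component of the Atiyah class along $T$ is the Kodaira--Spencer map. So the
kernel of the Kodaira--Spencer map at $t$ lies in the kernel of $\omega(\G)$.
\item[(d)] It is non-zero for a quasi-universal family on $M$. Indeed, the
Hodge isometry of Theorem \ref{known_cubic} sends $H^{3,1}(W)$ onto
$H^{2,0}(M)$, and up to a scalar it does so by pairing with this K\"unneth
component.
\end{itemize}

\begin{prop}
\label{common}
Let $\sigma\in\Stab(\D)$ be rational and let $\tau\in\Stab^{\dagger}(\D)$.
Every primitive class $v$ with $v^2>0$ is the class of an object which is
semistable for both $\sigma$ and $\tau$.
\end{prop}
\pf Let $M$ be the moduli space for a chamber whose closure contains $\tau$.
Its objects are $\tau$-semistable. We show that one of them is
$\sigma$-semistable.

First we put the HN filtrations for $\sigma$ in a family. The cubic $W$ is
defined over a countable algebraically closed field $k\subset\C$. A finite
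chain of morphisms in $D^b(W)$ is defined over a smooth finitely generated
$k$-subalgebra of $\C$. Hence there are countably many chains
$0=\E_0\to\cdots\to\E_n$, each on $W\times T$ for some smooth variety $T$, such
that every finite chain starting at zero occurs as a fibre. In each $T$,
consider the locus where the fibre is the HN filtration of an object of $M$.
Belonging to $\D$ and belonging to $M$ are open conditions, so this locus is
open by Lemma \ref{open}. The images of these loci cover $M$, so one of them
dominates $M$.

Take a multisection, pass to a Galois closure and shrink. We obtain a connected
finite \'etale Galois cover $p\colon T\to M^{\circ}$ of a dense open subset of
$M$, a tautological family $\E$ over $T$, and a filtration of $\E$ whose
factors $\G_1,\dots,\G_n$ restrict to the HN factors on every fibre.

Let $g$ be a deck transformation. By uniqueness of HN factors, $\G_i$ and
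$g^*\G_i$ have isomorphic fibres. Over a dense open set their fibrewise Hom
spaces form a vector bundle compatible with base change. So an isomorphism at a
general point extends to a neighbourhood, and $\omega(\G_i)$ is invariant under
$g$. It descends to a form on $M^{\circ}$. By (b) this form is regular on $M$,
since the trace of a regular form under a generically finite morphism of smooth
projective varieties is regular. Hence
\begin{equation*}
\omega(\G_i)=c_i\,p^*\omega_M\qquad(c_i\in\C),
\end{equation*}
where $\omega_M$ is the symplectic form of $M$.

By (a) and (d), some $c_i$ is non-zero. For this $i$ and any $t\in T$, property
(c) gives $e((\G_i)_t)\ge\dim M=e(\E_t)$. On the other hand, repeated use of
Lemma \ref{mukai} gives $\sum_l e((\G_l)_t)\le e(\E_t)$. So all other HN
factors are rigid. As there are no non-zero rigid objects, $n=1$.
\epf

\subsection{Comparison of phases}
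We use the common semistable objects to compare the two slicings. Spherical
objects play a similar role in \cite{Hu1}.

\medskip
\noindent{\bf Proof of Theorem \ref{cubic}.}
Let $\sigma\in\Stab(\D)$ be rational. Proposition \ref{common} and Lemma
\ref{ikeda} with $V=\Lambda_{\R}$ show that $Z_{\sigma}\in\Per$. So there is
$\tau\in\Stab^{\dagger}(\D)$ with $Z_{\tau}=Z_{\sigma}$ or
$Z_{\tau}=\overline{Z_{\sigma}}$. Let $\B$ be the set of objects $E$ with
$v(E)^2>0$ which are semistable for both $\sigma$ and $\tau$. For $E\in\B$
define an even integer by
\begin{equation*}
\delta(E):=
\begin{cases}
\phi_{\sigma}(E)-\phi_{\tau}(E)&\text{if }Z_{\tau}=Z_{\sigma},\\
\phi_{\sigma}(E)+\phi_{\tau}(E)&\text{if }Z_{\tau}=\overline{Z_{\sigma}}.
\end{cases}
\end{equation*}

We first show that $\delta$ is constant. Suppose that $E,E'\in\B$ satisfy
\begin{equation}
\label{near}
(v(E),v(E'))>0,\qquad\abv{\phi_{\tau}(E)-\phi_{\tau}(E')}<1.
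\end{equation}
Then $\Hom^k(E,E')\neq0$ for some odd $k$. By \eqref{range} for $\tau$ we have
$k=1$. By \eqref{range} for $\sigma$ we then have
$\abv{\phi_{\sigma}(E)-\phi_{\sigma}(E')}\le1$. Hence
$\abv{\delta(E)-\delta(E')}<2$, so $\delta(E)=\delta(E')$.

Now consider the space
\begin{equation*}
\{\,(v,\phi)\in\Lambda_{\R}\times\R\mid
v^2>0,\ Z_{\tau}(v)\in\R_{>0}e^{i\pi\phi}\,\}.
\end{equation*}
It retracts onto the universal cover of the punctured plane
$(\ker Z_{\tau})^{\perp}\setminus\{0\}$, so it is connected. By Proposition
\ref{common}, the pairs $(t\,v(E),\phi_{\tau}(E))$ with $t>0$ and $E\in\B$ are
dense in it. Each point has a neighbourhood in which any two such pairs satisfy
\eqref{near}. Therefore $\delta$ is constant.

If $Z_{\tau}=\overline{Z_{\sigma}}$, then $\delta(E[1])=\delta(E)+2$, a
contradiction. So $Z_{\tau}=Z_{\sigma}=:Z$. After an even shift of $\tau$,
every object of $\B$ has the same phase for $\sigma$ and $\tau$. Acting on both
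by one element of the universal cover of $GL_2^+(\R)$, we may also assume that
$Z\colon(\ker Z)^{\perp}\to\C$ is an isometry.

Let $G$ be $\sigma$-semistable of phase $\phi$. Let $A$ be its first HN factor
for $\tau$, of phase $\psi$, and let $1/2<\theta<1$. The vector
$w\in(\ker Z)^{\perp}$ with $Z(w)=e^{i\pi(\psi-\theta)}$ satisfies
\begin{equation*}
(w,v(A))=\abv{Z(A)}\cos\pi\theta<0.
\end{equation*}
So there are objects $E\in\B$ with $\chi(E,A)>0$ whose phase lies in
$(\psi-1,\psi)$ and is arbitrarily close to $\psi-\theta$. For these,
$\Hom(E,A)\neq0$ by \eqref{range}. The map $\Hom(E,A)\to\Hom(E,G)$ is
injective, because all $\tau$-phases of $\Cone(A\to G)[-1]$ are less than
$\psi-1$. Thus $\phi_{\sigma}(E)\le\phi$. Letting $\theta$ tend to $1/2$, we get
$\psi\le\phi+1/2$. Dually, the last HN factor of $G$ for $\tau$ has phase at
least $\phi-1/2$. Proposition \ref{standard} (3) gives $\sigma=\tau$.

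Every component contains a rational point, so
$\Stab(\D)=\Stab^{\dagger}(\D)$. The fundamental group of $\Per^+$ is infinite
cyclic and is generated by rotation of $Z$. This loop lifts to the shift
$[2]$, no non-zero power of which fixes a stability condition. Hence
$\Stab(\D)$ is the universal cover of $\Per^+$, which is contractible.
\epf

\end{document}
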